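\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\OK}{{\overline K}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\sA}{\mathcal A}
\newcommand{\sS}{\mathcal S}
\newcommand{\sU}{\mathcal U}
\newcommand{\sL}{\mathcal L}
\newcommand{\sO}{\mathcal O}
\newcommand{\fn}{\mathfrak n}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}

\begin{document}
\title[Effective geometric Bogomolov conjecture]{Effective geometric Bogomolov conjecture for hypersurfaces in arbitrary characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

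\begin{abstract}
We prove the geometric Bogomolov conjecture with optimal dependence on the degree for hypersurfaces of arbitrary abelian varieties over function fields of curves. In positive characteristic, we also give an explicit bound which is linear in the Faltings height.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper gives an effective form of the geometric Bogomolov conjecture for hypersurfaces, with the best possible exponent of the degree and with no hypothesis on the abelian variety. We first treat positive characteristic, by comparing two inequalities for the kernel of the Verschiebung. Characteristic $0$ then follows by reduction modulo a single prime.

\subsection{Abelian varieties and heights}
Let $k$ be an algebraically closed field, and let $K=k(S)$ for a smooth projective curve $S$ over $k$. Let $A$ be an abelian variety of dimension $g$ over $K$. Let $L$ be a symmetric ample line bundle on $A$, and let $\overline L$ be $L$ with its canonical metrics. Heights computed over a finite extension $K'$ are divided by $[K':K]$. The canonical height of a subvariety $X$ of $A$ or of $A_\OK$ is
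$$\hat h_L(X)=\frac{\overline L^{\dim X+1}\cdot X}{(\dim X+1)\deg_L(X)}.$$
For a divisor $X$, define the \emph{Mahler measure}
$$m(X)=\overline L^{g}\cdot X/\deg_L(A).$$
It does not depend on $L$. The \emph{Faltings height} $h(A)$ is the degree of the Hodge bundle $\Omega_A$ of a semi-abelian model of $A$ over a finite cover of $S$.

A subvariety of $A_\OK$ is \emph{special} if it is the sum of a torsion point, an abelian subvariety, and the image of a $k$-subvariety of the $\OK/k$-trace. A subvariety of $A$ is special if its geometric components are. Put $X(\epsilon)=\{x\in X(\OK):\hat h_L(x)<\epsilon\}$. By Zhang's inequalities \cite[\S4]{Gub07}, density of $X(\epsilon)$ implies $\hat h_L(X)\le\epsilon$, and $\hat h_L(X)=0$ implies density for all $\epsilon>0$. So the geometric Bogomolov conjecture, proved by Xie--Yuan \cite{XY}, reads
\begin{equation}\label{XY}
\hat h_L(X)=0\iff X\text{ is special}.
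\end{equation}

\subsection{Effective geometric Bogomolov conjecture}
Our main theorem replaces ``all $\epsilon>0$'' by a single $\epsilon$ of optimal size.

\begin{thm}\label{main}
Let $A$ be any abelian variety over $K$. There is $c>0$ such that every non-special hypersurface $X$ of $A$ satisfies $m(X)\ge c$. Hence a hypersurface $X$ of $A$ is special as soon as $X(\epsilon)$ is Zariski dense for one
$$\epsilon<\frac{c\,\deg_L(A)}{g\,\deg_L(X)}.$$
If $\operatorname{char}k=p>0$, then $c$ depends only on $g$ and $p$.
\end{thm}

The exponent of $\deg_L(X)$ is optimal, because $m([n]^*X)=m(X)$ for all $n\geq1$. Here $X$ is a variety over $K$. Over $\OK$ there is no such bound for all non-special hypersurfaces, as points of elliptic curves show. The next theorem gives a bound over $\OK$.

\begin{thm}\label{geom}
Assume $g\ge2$. Let $Y$ be a hypersurface of $A_\OK$ whose scheme-theoretic stabilizer is trivial.
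\begin{enumerate}
\item Assume $\operatorname{char}k=p>0$. Put $q=p$ for odd $p$, and $q=4$ for $p=2$. Then
$$m(Y)\ge\frac{h(A)}{12\,q^{g}}.$$
\item Assume that $\operatorname{char}k=0$ and that $A_\OK$ is isogenous to $E^g$ for an elliptic curve $E$. Then $m(Y)\ge 4^{-g-2}h(E)$.
\end{enumerate}
\end{thm}

Any hypersurface $Y$ other than a translate of an abelian subvariety is covered by passing to $A/\Stab(Y)$, which does not change $m$. Part (1) has no condition on the $p$-rank, the trace or the reduction of $A$. The condition on the stabilizer is needed, since one can pull back a hypersurface from $A^{(1/p^n)}$, whose height is $p^{-n}h(A)$.

\begin{cor}\label{prod}
\begin{enumerate}
\item If $A_\OK$ is isogenous to a product of elliptic curves, there is $c>0$ such that $\hat h_L(X)\ge c/\deg_L(X)$ for every non-special subvariety $X$ of $A$.
\item Let $\operatorname{char}k=0$, $A=E^g$ and $L=\sum_i\mathrm{pr}_i^*\sO((0))$. If $X\subset A_\OK$ has dimension $d$ and is not a translate of an abelian subvariety, then $\hat h_L(X)\ge d!\,4^{-d-3}h(E)/\deg_L(X)$.
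\end{enumerate}
\end{cor}

We recall some earlier work. The theorem of Xie--Yuan builds on Gubler \cite{Gub07} and Yamaki \cite{Yam}. Characteristic $0$ had been settled by Gao--Habegger \cite{GH} and Cantat--Gao--Habegger--Xie \cite{CGHX}. Over number fields, bounds of the above shape were conjectured by David--Philippon \cite{DP}; see Amoroso--David \cite{AD} and Galateau \cite{Gal} for results with a small loss in the degree.

The closest result to Theorem \ref{geom} is the height gap of Lin--Lu--Yap \cite[Theorem 1.2]{LLY}, which extends Gao--Ge--K\"uhne \cite{GGK} to all characteristics. For $X$ of any dimension, generating $A$ and with finite stabilizer, it gives $\hat h_L(X)\ge\varepsilon(g,\deg_LX)\,h(B)$ for some $B$ isogenous to $A$. The constant comes from an ultraproduct argument, which does not give its dependence on the degree. For divisors in characteristic $0$ with good reduction everywhere, a bound independent of the degree follows from Moret-Bailly's key formula and Bost's semistability theorem; cf.\ \cite[\S1.2]{LLY}.

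For $g=1$, Theorem \ref{main} is the elliptic Lehmer problem over function fields; see \cite{HS,Pac,Sil}. Our concern is $g\ge2$, but the case $g=1$ is needed, so we include a proof.

Two natural extensions are not proved here: optimal bounds in higher codimension for general $A$, and Theorem \ref{geom} for general $A$ in characteristic $0$.

\subsection{Plan of proof}
Let $T$ be the group of $\OK$-points of the kernel of the Verschiebung $A\to A^{(1/q)}$. Let $\Lambda$ measure how often its non-zero elements meet the zero section, and let $\mu$ be the smallest slope of $\Omega_A$. In \S\ref{sec:elkies}, we differentiate the equation of $Y+T$ and obtain $\Lambda-\mu\le2|T|\,m(Y)$. This extends Elkies' inequality for elliptic curves, which underlies \cite{HS}. The use of $p$-torsion points near the origin goes back to \cite{AD}.

For non-ordinary $A$, the group $T$ may be trivial. In \S\ref{sec:isog}, we use a lemma of Tate to show that the drop of the Faltings height along the Verschiebung must be paid for by $\Lambda$ or by $-\mu$. This proves Theorem \ref{geom}(1). Relations between $\Omega_A$ and $p$-torsion were studied earlier by R\"ossler \cite{Ros}.

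In characteristic $0$, we construct rational functions of small height from a divisor of small measure. In \S\ref{sec:power}, such a function contradicts a spectral gap, as in the gonality bounds of Li--Yau and Abramovich \cite{Abr}. In \S\ref{sec:red}, it contradicts Theorem \ref{main} in characteristic $p$, which is proved in \S\ref{sec:charp}. We conclude in \S\ref{sec:final}.

\subsection{Notation and terminology}
\begin{itemize}
\item Subvarieties are closed and integral. A hypersurface is a subvariety of codimension $1$.
\item $T_a$ is the translation by $a$, and $L^g=\deg_L(A)$.
\item For $v\in S(k)$, we put $|\cdot|_v=e^{-\mathrm{ord}_v}$, and $\C_v$ is the completed algebraic closure of $K_v$.
\end{itemize}

\section{An Elkies type of inequality}\label{sec:elkies}
The statements of this section and the next are homogeneous under finite extensions of $K$. So we assume that the abelian varieties are semistable and that all data are defined over $K$.

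Let $z_1,\dots,z_g$ be formal coordinates of the semi-abelian model along the zero section at $v$. For $x\in A(K)$, put $d_v(x)=\max_i|z_i(x)|_v$ if $x$ reduces to $0$, and $d_v(x)=1$ otherwise. The model also defines norms $\|\cdot\|_v$ on $\Lie A$. Put
$$\lambda(x)=-\sum_v\log d_v(x)\ge0\quad(x\ne0),\qquad \mu(A)=\inf_{0\ne\xi\in\Lie A_\OK}\ \sum_v\log\|\xi\|_v,$$
with the usual normalization over extensions of $K$. Thus $\mu(A)$ is the largest $t$ such that the twist $\Omega_A\langle-t\rangle$ is nef. Tensor products of nef bundles are nef in every characteristic \cite{Bar}. Hence
\begin{equation}\label{slope}
\mu(A)\le h(A)/g,\qquad j\,\mu(A)\le\deg\mathcal Q
\end{equation}
for every quotient line bundle $\mathcal Q$ of $\Sym^j\Omega_A$. This section proves the following result.

\begin{pro}\label{elkies}
Let $Y\subset A_\OK$ be a hypersurface with trivial stabilizer, and let $T\subset A(\OK)$ be finite and non-empty. Then
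$$\frac1{|T|}\sum_{t,t'\in T,\ t\ne t'}\lambda(t-t')\le\mu(A)+2\sum_{t\in T}m(Y+t).$$
\end{pro}

\subsection{Mahler measures}
Let $\Sigma_v\subset A_{\C_v}^{\rm an}$ be the skeleton. It is a real torus, with Haar probability measure $\nu_v$. Let $A^0_v$ be the analytic subgroup of points reducing to the identity component. We use the following facts from \cite{BL,Gub10}.
\begin{itemize}
\item[(a)] We have $c_1(\overline L)_v^g=L^g\nu_v$. Translations act on $\Sigma_v$ by translations, and those by $A^0_v(\C_v)$ act trivially. The origin of $\Sigma_v$ is the Gauss point $\zeta_v$ of $A_v^0$. For $n$ invertible in $k$, the map $t\mapsto\zeta_v+t$ sends $A[n]$ onto $\Sigma_v[n]$.
\item[(b)] Over any complete algebraically closed extension of $\C_v$, a translate of a canonical metric is canonical up to a constant. On $A^0_v$, a canonical metric is, up to a constant, the metric of a line bundle on the formal completion of the semi-abelian model.
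\end{itemize}

\begin{lem}\label{mahler}
Let $X=\dv f$ for a rational section $f$ of a rigidified line bundle $M$, endowed with its canonical metrics.
\begin{enumerate}
\item $m(X)=\sum_v\int\log\|f\|_v\,d\nu_v$. In particular, $m(X)\in\Z$ if $A$ has good reduction everywhere.
\item $m(\psi^*X)=m(X)$ for every surjective homomorphism $\psi:A'\to A$.
\item $m(T_a^*X)=m(X)+\hat h_M(a)$ for $a\in A(\OK)$.
\end{enumerate}
\end{lem}
\begin{proof}
Scaling by $[n]$ gives $\overline L^g\cdot\overline M=0$. So (1) follows from (a) and the induction formula of \cite{CLT}; see also \cite[\S10]{dJLS}. Part (2) follows from $\psi_*\nu_v=\nu_v$. For (3), the measure $\nu_v$ is translation invariant, and the metrics of $T_a^*\overline M$ differ from the canonical ones by constants whose total degree is $\hat h_M(a)$.
\end{proof}

\subsection{Proof of Proposition \ref{elkies}}
The divisor $Z=\sum_{t\in T}(Y+t)$ is reduced and ample. Some translate of $Z$ has a symmetric line bundle, and this translate has measure at most $m(Z)$ by Lemma \ref{mahler}(3). So we may assume that $M=\sO(Z)$ is symmetric. Let $F=\prod_tf_t$ be its canonical section, with $\dv f_t=Y+t$.

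Fix $0\ne\xi\in\Lie A$, viewed as an invariant vector field. Then $\partial_\xi F$ is a section of $M|_Z$. It is non-zero on each component, since otherwise $\xi\in\Lie\Stab(Y)$.

Fix $v$ and write $\omega=c_1(\overline M)_v$. Let $P$ be the set of torsion points of $A_v^0(\C_v)$ of order invertible in $k$. Their reductions are dense in the semi-abelian special fiber, so $P$ is also Zariski dense in $A$. Put
$$\Phi(x)=\sup_{a\in P}\log\|F(x+a)\|.$$

We first claim that
\begin{equation}\label{energy}
\int_Z\Phi\,\omega^{g-1}\le\int_A\log\|F\|\,\omega^g.
\end{equation}
Let $\psi=\max_a\log\|F(\cdot+a)\|$, where $a$ runs over a finite subset of $P$ so large that the translates of $F$ have no common zero. Suitable powers of these translates are sections of a power of $M$. So $\|\cdot\|e^{-\psi}$ is a root of a Fubini--Study metric, and $\omega+dd^c\psi\ge0$. We have $\psi\ge\log\|F\|$ if the subset contains $0$, with equality on $\Sigma_v$ by (a). The symmetry of local heights \cite{CLT} gives
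\begin{align*}
\int_Z\psi\,\omega^{g-1}&=\int_A\psi\,\omega^g+\int_A\log\|F\|\,dd^c\psi\wedge\omega^{g-1}\\
&=\int_A\log\|F\|\,(\omega+dd^c\psi)\wedge\omega^{g-1}\\
&\le\int_A\psi\,(\omega+dd^c\psi)\wedge\omega^{g-1}\le\int_A\psi\,\omega^g=\int_A\log\|F\|\,\omega^g.
\end{align*}
The last inequality is the local Hodge index theorem \cite[\S2]{YZ}. Monotone convergence gives \eqref{energy}.

Next, for $x\in(Y+t)^{\rm an}$, we claim that
\begin{equation}\label{schwarz}
\log\|\partial_\xi F(x)\|\le\Phi(x)+\log\|\xi\|_v+\sum_{t'\ne t}\log d_v(t'-t).
\end{equation}
Extend scalars so that $x$ is a rational point. By (b), for $a\in A^0_v$ we can write $\|f_{t'}(x+a)\|=C_{t'}\|u_{t'}(a)\|$, where $u_{t'}$ is a section of a formal line bundle with non-zero reduction. Some $a\in P$ reduces outside the zeros of all these reductions, so $\Phi(x)=\sum_{t'}\log C_{t'}$.

On the residue class of $0$, each $u_{t'}$ is a power series in $z_1,\dots,z_g$ with integral coefficients. Hence $|\partial_\xi u_t(0)|\le\|\xi\|_v$. If $d_v(t'-t)<1$, then $u_{t'}$ vanishes at $t'-t$, because $x+t'-t\in Y+t'$. So $|u_{t'}(0)|\le d_v(t'-t)$ in all cases. Since $\partial_\xi F=\partial_\xi f_t\cdot\prod_{t'\ne t}f_{t'}$ on $Y+t$, this proves \eqref{schwarz}.

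Finally, $\overline M$ is nef, so the induction formula gives
$$M^g\,m(Z)=\overline M^g\cdot Z\ge-\sum_v\int_Z\log\|\partial_\xi F\|_v\,c_1(\overline M)_v^{g-1}.$$
Each $Y+t$ has mass $M^g/|T|$. By \eqref{energy}, \eqref{schwarz} and Lemma \ref{mahler}(1),
$$m(Z)\ge-m(Z)-\sum_v\log\|\xi\|_v+\frac1{|T|}\sum_{t\ne t'}\lambda(t-t').$$
Take the infimum over $\xi$. \qed

\section{Faltings heights and isogenies}\label{sec:isog}
This section proves the following inequality and deduces Theorem \ref{geom}(1).

\begin{pro}\label{isog}
Let $\phi:A\to A'$ be an isogeny. Put $T=(\ker\phi)(\OK)$ and $\Lambda=\sum_{0\ne t\in T}\lambda(t)$. There is an integer $j\ge0$ with $(j+1)|T|\le\deg\phi$ and
$$h(A)-h(A')\le(j+1)\Lambda-j\,\mu(A).$$
\end{pro}

We use Tate's lemma \cite[\S2]{dSRS}. Let $O$ be a field or a complete discrete valuation ring, and let $R=O[[z_1,\dots,z_g]]/(\phi_1,\dots,\phi_g)$ be finite and flat over $O$, where $\phi_i=\sum_la_{il}z_l$. Then $\delta=\det(a_{il})\in R$ is independent of the choice of the $a_{il}$, and the annihilator of $(z_1,\dots,z_g)$ is the free module $O\delta$.

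\begin{proof}
Let $(R_0,\mathfrak m)$ be the local ring of $\ker\phi$ at $0$. Its length is $\deg\phi/|T|$. Let $j$ be the largest integer with $\mathfrak m^j\ne0$. Then $(j+1)|T|\le\deg\phi$.

Apply Tate's lemma over $K$, with $\phi_i$ the pull-backs of formal coordinates of $A'$. It gives $\mathfrak m^j=K\delta$. As $\mathfrak m\delta=0$, a change of coordinates on $A'$ or on $A$ multiplies or divides $\delta$ by its Jacobian determinant at $0$. So $\delta$ identifies $\mathfrak m^j$ with the generic fiber of $\mathcal N=\det\Omega_{A'}\otimes(\det\Omega_A)^{-1}$. Multiplication then defines a non-zero map
$$\rho:\Sym^j\Omega_{A,K}\longrightarrow\mathcal N_K.$$

We bound $\rho$ at a place $v$. The isogeny extends to a quasi-finite flat map of semi-abelian models. In integral coordinates, $R=O_v[[z]]/(\phi_1,\dots,\phi_g)$ is therefore finite and flat over the completed local ring $O_v$. The algebra $R\otimes K_v$ is a product of copies of $R_0\otimes K_v$, indexed by the points $t\in T$ reducing to $0$. For each such $t\ne0$, choose a coordinate $z_t$ among the $z_i$ with $|z_t(t)|_v=d_v(t)$. For a monomial $z^\alpha$ of degree $j$, put
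$$w=z^\alpha\prod_{t\ne0}\bigl(z_t-z_t(t)\bigr)^{j+1}\in R.$$
Then $w$ is zero in the factors with $t\ne0$. In the factor $t=0$, it equals $\pm z^\alpha\prod_tz_t(t)^{j+1}$. So $w$ is killed by all $z_i$, and $w\in O_v\delta$ by Tate's lemma. This shows that $\|\rho\|_v\le\prod_{t\ne0}d_v(t)^{-j-1}$.

Hence the image of $\Sym^j\Omega_A$ under $\rho$ is a line bundle of degree at most $\deg\mathcal N+(j+1)\Lambda$. We conclude by \eqref{slope}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geom}(1)]
Over $K^{1/q}$, write $A=(A')^{(q)}$, and let $\phi:A\to A'$ be the (iterated) Verschiebung. Then $\deg\phi=q^g$ and $h(A')=h(A)/q$. Translation by a torsion point preserves $m$, so Proposition \ref{elkies} gives $\Lambda-\mu(A)\le2|T|\,m(Y)$. By Proposition \ref{isog} and \eqref{slope},
$$\Bigl(1-\frac1q\Bigr)h(A)\le(j+1)\bigl(\Lambda-\mu(A)\bigr)+\mu(A)\le2q^g\,m(Y)+\frac{h(A)}g.$$
Since $h(A)\ge0$ and $1-1/q-1/g\ge1/6$, the theorem follows.
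\end{proof}

\section{Powers of an elliptic curve}\label{sec:power}
This section proves Theorem \ref{geom}(2). We may assume that $k=\C$, that $E$ is semistable and non-isotrivial, and that $Y$, $A[2]$ and the isogeny are defined over $K$.

\subsection{A function of small height}
Identify the $2$-adic Tate module $V_2A$ with $V_2E\otimes\Q_2^g$. At every bad place, the toric part has the form $e\otimes\Q_2^g$. View linear forms on $V_2A$ as $2\times g$ matrices. Then a fixed $2\times2$ minor is a non-zero quadratic form $Q$ which vanishes on the annihilator of every toric part. Scale $Q$ so that its values on the dual of $T_2A$ are integral and not all even. A vector with odd value defines a character $\chi:A[2]\to\{\pm1\}$. This vector is not congruent modulo $2$ to a zero of $Q$, so $\chi$ is non-trivial on $A_v^0[2]$ for every $v$.

The non-zero divisor $\sum_{t\in A[2]}\chi(t)\,T_t^*Y$ is principal by the theorem of the square. Let $G$ be a function with this divisor. After extending $K$ and scaling $G$, we have $G\cdot T_t^*G=\pm1$ whenever $\chi(t)=-1$. By (a), $|G|_v=1$ on every skeleton. The polar divisor of $G$ has measure $2^{2g-1}m(Y)$.

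Let $C$ be the cross-ratio of $G(x_1),\dots,G(x_4)$, a rational function on $A^4$. For $a\in\C$, the fiber $\{C=a\}$ is contained in the zero divisor of a polynomial over $\C$ of degree one in each $G(x_i)$. By Lemma \ref{mahler},
\begin{equation}\label{cross}
m(\{C=a\})\le2^{2g+1}m(Y).
\end{equation}

\subsection{A spectral gap}
Over the locus $U\subset S$ of good reduction, $A^4$ defines a flat bundle of real tori. Its horizontal leaves are the Betti leaves. The canonical height of a divisor is the integral over it of the top power of the Betti form \cite[Theorem B]{GV}. So its Mahler measure counts its intersection points with the local leaves, integrated against the Haar probability measure.

Identify $\mathbb P^1(\C)$ conformally with the unit sphere in $\mathbb R^3$, in such a way that the permutations of the four variables act on the cross-ratio by rotations. These rotations fix no non-zero vector. So $C$ becomes an $\mathbb R^3$-valued function $F$ with $|F|=1$ and with mean zero on each fiber. Its Dirichlet integral $D(F)$ along the leaves is twice the area covered. By \eqref{cross},
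$$D(F)\le8\pi\cdot2^{2g+1}m(Y).$$

The Fourier coefficients of $F$ form a function $\widehat F$ on the covering space of $U$ whose points are the non-zero characters of the fibers. Let $\tau$ be the period of $E$. Give $U$ the pull-back of the hyperbolic metric, whose total area is $4\pi h(E)$. Locally a character has rational coordinates $(c_i,d_i)_{i\le4g}$, and
$$N=\sum_i|c_i\tau+d_i|^2/\operatorname{Im}\tau$$
is a function on the covering space. The logarithm of each non-zero term has Laplacian $1$ and gradient of norm $1$. Therefore $|\nabla\log N|\le1\le\Delta\log N\le2$. For $\beta\in C_c^\infty(U)$, integration by parts gives
$$\|\beta\widehat F\|_2^2\le\int|\beta\widehat F|^2\,\Delta\log N\le2\,\|\beta\widehat F\|_2\,\|\nabla(\beta\widehat F)\|_2.$$
Points have capacity zero, so we can let $\beta\to1$ with $\|\nabla\beta\|_2\to0$. By Parseval's formula, $4\pi h(E)\le4D(F)$. The two bounds on $D(F)$ give $m(Y)\ge4^{-g-2}h(E)$. \qed

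\section{The main theorem in positive characteristic}\label{sec:charp}
In this section $\operatorname{char}k=p>0$. We first treat elliptic curves, for which $m((x))=\hat h(x)$ is the canonical height attached to the divisor $(0)$.

\begin{pro}\label{ell}
Let $E$ be an elliptic curve over $K$, and let $x\in E(K)$. Then $\hat h(x)=0$ or $\hat h(x)\ge1/(288p^4)$.
\end{pro}

The proof is a Frobenius congruence in the manner of Dobrowolski \cite{Dob}. Over number fields, a supersingular prime is used for the Lehmer problem by Mello \cite{Mel}.

\subsection{Conjugates and $p$-power torsion}
Assume that $j(E)\notin K^p$. For $x\in E(\OK)$, write $[K(x):K]=n(x)p^{i(x)}$, where $n(x)$ is the separable degree. Put $\eta(x)=[K(x):K]\,\hat h(x)$.

We have $i(x)\le i$ if and only if $x$ is defined over $(K^{\rm sep})^{1/p^i}$. So $i(x\pm y)\le\max(i(x),i(y))$. As $[p]$ factors through Frobenius, $i(px)\le\max(i(x)-1,0)$. Moreover,
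\begin{equation}\label{insep}
i(t)=r\quad\text{if $t$ has order $p^r$}.
\end{equation}
Indeed, $i(t)\le r$ because the Verschiebung is \'etale. If $i(t)<r$, there is a separable point of order $p$. Then $E$ is a Frobenius twist over $K^{\rm sep}$, contrary to the assumption on $j(E)$.

\begin{lem}\label{conj}
For every non-torsion $x$ there is a non-torsion $y$ with $\eta(y)\le2\eta(x)$, such that no two distinct conjugates of $y$ differ by a point of $p$-power order.
\end{lem}
\begin{proof}
We use induction on $[K(x):K]$. Let $\Gamma$ be the group of $\gamma\in\mathrm{Aut}(\OK/K)$ such that $\gamma x-x$ has $p$-power order, and let $p^r$ be the largest of these orders. By \eqref{insep}, $r\le i(x)$. We may assume $r\ge1$. The group $\Gamma$ acts affinely on $x+E[p^r](\OK)\simeq\Z/p^r$.

Suppose that some element acts by a non-zero translation. Then the orbit of $x$ is stable under $E[p](\OK)$. So $[K(px):K]\le p^{-2}[K(x):K]$, and we replace $x$ by $px$.

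Otherwise the image $\Delta$ of $\Gamma$ embeds in $(\Z/p^r)^\times$. A computation with a generator shows that $H^1(\Delta,\Z/p^r)=0$ if $p$ is odd, or if $p=2$ and $\Delta$ consists of elements congruent to $1$ modulo $4$. So this group is always killed by $\epsilon$, where $\epsilon=1$ for odd $p$ and $\epsilon=2$ for $p=2$. Hence $\Gamma$ fixes a point $y=\epsilon x+t$ with $p^rt=0$. If $\gamma y-y$ has $p$-power order, then $\gamma\in\Gamma$, so $\gamma y=y$. Finally $i(y)\le i(x)$, $n(y)\le n(x)/2$ and $\hat h(y)\le4\hat h(x)$.
\end{proof}

\subsection{Proof of Proposition \ref{ell}}
If $E$ is isotrivial, it becomes constant over an extension of degree at most $24$. Then Lemma \ref{mahler}(1) applies.

For the other case, take $N=3$ if $p\ne3$, and $N=4$ if $p=3$. Let $E_0/K_0$ be the universal curve over the modular curve $X(N)_k$, and put $h=h(E_0)$. Then $|\mathrm{SL}_2(\Z/N)|=24h$. So $E$ becomes a base change of $E_0$ over an extension of degree at most $24h$. By Lemma \ref{conj}, it suffices to prove
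\begin{equation}\label{univ}
\eta(y)\ge h/(6p^4)
\end{equation}
for $y\in E_0(\overline{K_0})$ as in that lemma.

There are $(p-1)h$ supersingular places \cite[12.4.3]{KM}. Every supersingular curve has models over $\mathbb F_{p^2}$ with Frobenius $p$ and $-p$. Choose $\pi=\pm p$ with $\pi\equiv1\bmod N$. Then the supersingular places are $\mathbb F_{p^2}$-rational, and their fibers have Frobenius $[\pi]$. The automorphism $a\mapsto a^{p^2}$ of $k$ acts on $K_0$ through the coefficients. Extend it to an automorphism $\sigma$ of $\overline{K_0}$.

Let $P$ be the orbit of $y$. Put $n=n(y)$, $i=i(y)$, $b=\lceil i/2\rceil$, and
$$P_l=\pi^l\sigma^{-l}P\qquad(l=0,1,2).$$
Each set $p^bP_l$ is an orbit with $n$ elements, of height $p^{2b+2l}\hat h(y)$. In particular these three sets are disjoint.

Let $v$ be a supersingular place. Split $P$ into local Galois orbits $P_w$, with $e_w$ elements each. The points of $P_w$ have a common reduction; lift it to $a_w\in E_0(K_{0,v})$. Since $\sigma$ acts as $[\pi]$ on the fiber, each $P_l$ has a corresponding part of $e_w$ points with the same reduction. For a point $z$ of this part, the formal parameter of $z-a_w$ has valuation at least $1/(e_wp^i)$, since $z$ has local degree at most $e_wp^i$.

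The formal group of the fiber has height $2$. So $[p]$ sends valuation $s>0$ to valuation at least $\min(1,p^2s)$. Thus the parameter of $p^b(z-a_w)$ has valuation at least $1/e_w$. It follows that, for $l\ne l'$, the place $v$ contributes at least $\sum_we_w^2/e_w=n$ to the sum of $\lambda$ over $p^bP_l-p^bP_{l'}$.

Apply Proposition \ref{elkies} to $Y=\{0\}$ and $T=\bigcup_lp^bP_l$. We get
$$2(p-1)h\le h+2(1+p^2+p^4)\,np^{2b}\hat h(y).$$
Since $p^{2b}\le p^{i+1}$ and $3p^3(2p-3)\ge1+p^2+p^4$, this gives \eqref{univ}. \qed

\subsection{Proof of Theorem \ref{main} for $p>0$}
Let $X$ be a non-special hypersurface, so that $m(X)>0$ by \eqref{XY}. Let $K'$ be the algebraic closure of $K$ in the function field of $X$. As $[K':K'^p]=p$, this function field is separable over $K'$ by Mac Lane's theorem. So $X$ is the birational image of a geometrically integral hypersurface $Y$ of $A_{K'}$. The measure of $Y$ relative to the ground field $K'$ is $m(X)$.

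Take $K'$ as the ground field and divide by $\Stab(Y)$. By Lemma \ref{mahler}(2), we may assume that the stabilizer is trivial. If now $\dim A=1$, Proposition \ref{ell} applies.

Otherwise, $A$ is semistable over an extension of degree at most $4^{4g^2}$. Over it, $h(A)$ is a non-negative integer, and it is zero only if $A$ has good reduction everywhere \cite[V.2.2]{FC}. By Theorem \ref{geom}(1) or Lemma \ref{mahler}(1), $m(X)\ge4^{-4g^2}/(12q^g)$. \qed

We denote by $c(g,p)$ the constant just obtained.

\section{Reduction modulo $p$}\label{sec:red}
Let $\kappa$ be an uncountable algebraically closed field of characteristic $p>3$. In this section $k$ is an algebraic closure of $W(\kappa)[1/p]$. Let $O$ be the ring of integers of a finite subextension, which we enlarge when needed. Assume that we have:
\begin{itemize}
\item a smooth projective model $\sS$ of $S$ over $O$, and the complement $\sU$ of finitely many disjoint sections;
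\item a semi-abelian model $\pi:\sA\to\sS$ of $A$ which is abelian over $\sU$;
\item an integral projective $\sS$-scheme $\mathcal P$ containing $\sA$ as an open subscheme, and an ample line bundle $\sL$ on $\mathcal P$ extending $L$.
\end{itemize}
Assume also that $A[3]\subset A(K)$. A tilde denotes reduction. Thus $\wt A$ is an abelian variety over $\kappa(\wt S)$, and a divisor $X$ on $A$ has a reduction $\wt X$ on $\wt A$. The aim of this section is to show that reduction is injective on divisors of small measure.

\begin{pro}\label{inj}
Assume that $\wt A$ has no non-zero isotrivial factor. There is $c>0$ with the following property. If $Z^+,Z^-$ are effective divisors on $A$ with $\wt Z^+=\wt Z^-$ and $m(Z^+)+m(Z^-)<c$, then $Z^+=Z^-$.
\end{pro}

\subsection{Vertical components}
Let $X$ be an effective divisor on $A$. The special fiber of its closure in $\sA$ is the sum of the closure of $\wt X$ and a vertical divisor $\pi^*\fn(X)$. Here $\fn(X)$ is an effective divisor on $\wt S$.

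Let $n$ run over the powers of $3$. The Galois group of $K(A[n])/K$ is a $3$-group. By Grothendieck's specialization theorem \cite[XIII]{SGA}, this extension has a smooth projective model $\rho_n:\sS_n\to\sS$. It is \'etale over $\sU$, and its boundary consists of disjoint sections. Since $[n]:\sA\to\sA$ is \'etale and $[n]^*[n]_*X=\sum_{t\in A[n]}T_t^*X$, we have
\begin{equation}\label{sum}
\sum_{t\in A[n]}\fn(T_t^*X)=\rho_n^*\,\fn([n]_*X).
\end{equation}

\begin{lem}\label{semi}
We have
$$m(\wt X)+\frac1{L^g}\limsup_n\frac{\deg\fn([n]_*X)}{n^{2g}}\le m(X).$$
In particular, $m(X)\ge1/L^g$ if $\fn(X)$ meets $\wt U$.
\end{lem}
\begin{proof}
The closure of $[n]_*X$ in $\mathcal P$ is flat over $O$, so its two fibers have the same $\sL$-degree. The special fiber contains the closure of $[n]_*\wt X$. It also contains $\deg\fn([n]_*X)$ vertical components, counted with multiplicity, each of degree at least $1$. Divide by $n^{2g}$. By Tate's limit, the degrees of the closures of $[n]_*X$ and $[n]_*\wt X$ then tend to $L^gm(X)$ and $L^gm(\wt X)$. This proves the inequality.

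Over $\wt U$, every term on the left of \eqref{sum} equals $\rho_n^*\fn(X)$. This gives the last assertion.
\end{proof}

\subsection{Proof of Proposition \ref{inj}}
Put $\eta=m(Z^+)+m(Z^-)$, and suppose that $Z=Z^+-Z^-\ne0$. We may remove common components. If $Z$ is invariant under $A[3]$, write $Z^\pm=[3]^*Z_1^\pm$. This preserves the hypotheses and lowers the degree. So we may assume that $T_a^*Z\ne Z$ for some $a\in A[3]$.

The homomorphism $A\to A^\vee$ defined by $Z$ reduces to $0$, so it is $0$. Hence $T_a^*Z-Z=\dv G_0$ for a rational function $G_0$. Scale $G_0$ so that it has a non-zero reduction. This reduction has no zeros or poles on $\wt A$, so it lies in $\kappa(\wt S)$. Put $G=T_a^*G_0/G_0$. Then $\wt G=1$, and $G$ has no vertical zeros or poles over $\sU$.

Since $T_a^*$ has finite order, $\dv G=(T_a^*-1)^2Z$ is non-zero. The divisors $X^+$ of zeros and $X^-$ of poles of $G$ satisfy $m(X^\pm)\le2\eta$.

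For $t\in A[n]$, the vertical part of the divisor of $T_t^*G$ on $\sA\times_\sS\sS_n$ is $\pi^*\mathfrak d_t$, where $\mathfrak d_t$ is a combination of boundary sections. Restricting to the special fiber gives
$$\wt{\mathfrak d}_t=\fn(T_t^*X^-)-\fn(T_t^*X^+).$$
The boundary sections are disjoint. So the negative part of $\mathfrak d_t$ has degree at most $\deg\fn(T_t^*X^+)$. Sum over $t$, use \eqref{sum}, and divide by $\deg\rho_n$:
$$\sum_v\sum_{t\in A[n]}\log^+|G(\zeta_v+t)|_v\le\deg\fn([n]_*X^+).$$
After division by $n^{2g}$, the left side consists of Riemann sums of continuous functions on the skeleta. Lemma \ref{semi} gives $\sum_v\int\log^+|G|_v\,d\nu_v\le L^gm(X^+)$. By Lemma \ref{mahler}(1), every fiber of $G$ over a point of $k$ has measure at most
\begin{equation}\label{pencil}
m(X^-)+L^gm(X^+)\le2(L^g+1)\eta.
\end{equation}

Consider the span of $1$ and $G$ over $\operatorname{Frac}O$. Its elements which are regular at the generic point of the special fiber form a free $O$-module, with a basis $1,G_1$. Then $\wt G_1\notin\kappa$. For $u\in O$, let $X_u$ be the zero divisor of $G_1-u$ on $A$. It is a fiber of $G$. For all but finitely many $u$, the function $G_1-u$ has no vertical zeros over $\sU$. Then the special fiber of the closure of $X_u$ contains the zero divisor of $\wt G_1-\wt u$ over $\wt U$.

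If $\wt G_1\in\kappa(\wt S)$, then $\fn(X_u)$ meets $\wt U$ for general $\wt u$. So $m(X_u)\ge1/L^g$.

Otherwise, the zero divisors of the functions $\wt G_1-\wt u$ on $\wt A$ are non-zero, and no two have a common component. The special hypersurfaces of $\wt A$ are torsion, so there are only countably many. Hence some $\wt X_u$ has a non-special component, and $m(X_u)\ge m(\wt X_u)\ge c(g,p)$.

In both cases, \eqref{pencil} gives a positive lower bound for $\eta$ which is independent of $Z$. \qed

\section{Proof of the main theorem}\label{sec:final}
It remains to prove Theorem \ref{main} when $\operatorname{char}k=0$. We may replace $K$ by a finite extension and $A$ by an isogenous variety. So assume $A=A_0\times A_1$, where $A_0$ is constant and $A_1$ has trivial $\OK/k$-trace.

Suppose that the theorem holds for $A_1$, and let $X\subset A$ be a hypersurface of small measure. If $X=X_0\times A_1$, then $m(X)$ is an integer, hence $0$. Otherwise $X$ dominates $A_0$. For general $a\in A_0(k)$, the fiber $X_a$ is a divisor on $A_1$. Lemma \ref{mahler} and the maximum principle on $A_0$ give $m(X_a)\le m(X)$. So the components of $X_a$ are special. Then points of height $0$ are dense in $X$, and $X$ is special by \eqref{XY}.

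We may therefore assume the following.
\begin{itemize}
\item[(i)] $A$ is semistable, has trivial $\OK/k$-trace, and $A[3]\subset A(K)$.
\item[(ii)] $A=B\times\prod_iE_i^{n_i}$, where the elliptic curves $E_i$ are pairwise non-isogenous over $\OK$, and $B$ is a product of geometrically simple varieties of dimension at least $2$.
\end{itemize}
Spread $S$, $A$ and the models out over a finitely generated ring, and embed this ring in $W(\kappa)$ for one large prime $p$. Every finitely generated extension of its fraction field embeds in the algebraic closure of $W(\kappa)[1/p]$. Heights do not change under extension of the constants. So we may assume that we are in the situation of \S\ref{sec:red}.

\subsection{Lifting special divisors}
\begin{lem}\label{factors}
The variety $\wt A$ has no non-zero isotrivial factor. Every geometric abelian subvariety of codimension $1$ is the kernel of a map $\wt A\to\wt E_i$ given by a primitive vector of $\Z^{n_i}$.
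\end{lem}
\begin{proof}
By Grothendieck's specialization theorem, $A$ and $\wt A$ have the same $3$-adic geometric monodromy group. By (i) and the Lang--N\'eron theorem, no open subgroup fixes a non-zero vector. This proves the first assertion.

Let $A^b$ be the product of the simple factors of $A$ which have a place of bad reduction. Every elliptic factor of $\wt A$ has bad reduction somewhere, so it is a factor of $\wt A^b$. It thus suffices to show that $A^b$ and $\wt A^b$ have the same geometric endomorphism algebra. The second algebra contains the first, and it commutes with an open subgroup of the monodromy group. So it suffices to prove the following over $\C$, on any finite cover of $S$: all endomorphisms of the local system $\mathbb V=H_1(A^b,\Q)$ come from $\End(A^b)\otimes\Q$.

We use the semisimplicity theorem and the theorem of the fixed part \cite[\S4]{Del}. Consider the largest local subsystem of $\mathbb V_\C$ with trivial local monodromy. It is defined over $\Q$ and is a sum of isotypic components. So it comes from an abelian subvariety of $A^b$ with good reduction everywhere, and it is $0$.

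The image of an endomorphism of $\mathbb V_\C$ of Hodge type $(1,-1)$ has pure Hodge type. So it is unitary, and the unipotent local monodromies act trivially on it. Hence it is $0$. Thus all endomorphisms of $\mathbb V$ have type $(0,0)$, as required.
\end{proof}

\begin{lem}\label{lift}
If $p$ is large, every special hypersurface of $\wt A$ is the reduction of a $\Z$-linear combination of special hypersurfaces of $A$.
\end{lem}
\begin{proof}
By Lemma \ref{factors}, it suffices to treat a closed torsion point $P$ of $\wt E$, where $E=E_i$. Write one of its geometric points as $z+t$, where $z$ has order prime to $p$ and $t$ has order $p^r$. The covers defined by torsion of order prime to $p$ are tame. So the closed point of $z$ is the reduction of a closed torsion point $Q$ of $E$. This settles the case $r=0$.

For $p$ large, the $j$-map of $\wt E$ is separable. Moreover, it is \'etale at some supersingular point of $\wt U$ with $j\ne0,1728$, since there are about $p/12$ supersingular values. By Igusa's theorem \cite[12.6]{KM}, inertia at this point is transitive on the points of order $p^r$. It fixes $z$. So the geometric points of $P$ are all sums of a conjugate of $z$ and a point of order $p^r$. Each has multiplicity $p^r$ by \eqref{insep}. Therefore $P$ is the reduction of
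$$(Q+E[p^r])-p\,(Q+E[p^{r-1}]),$$
where $Q+E[n]$ denotes the divisor $\sum_{s\in E[n]}T_s^*Q$.
\end{proof}

\subsection{End of the proofs}
\begin{proof}[Proof of Theorem \ref{main}]
Let $X$ be a hypersurface of $A$ such that $m(X)$ is smaller than $c(g,p)$ and than the constant of Proposition \ref{inj}. By Lemma \ref{semi} and \S\ref{sec:charp}, all components of $\wt X$ are special. By Lemma \ref{lift}, we have $\wt X=\wt D^+-\wt D^-$ for effective divisors $D^\pm$ on $A$ with special components. Since $m(D^\pm)=0$, Proposition \ref{inj} gives $X+D^-=D^+$. So $X$ is special.

The assertion on $X(\epsilon)$ follows from $\hat h_L(X)=m(X)\deg_L(A)/(g\deg_L(X))$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{prod}]
For (1), a finite extension, an isogeny and a change of polarization only affect the constant. So let $A=\prod_iE_i$ and $L=\sum_i\mathrm{pr}_i^*\sO((0))$. The square of each canonically metrized summand is numerically trivial. For $d=\dim X$, this gives
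$$\overline L^{d+1}\cdot X=(d+1)!\sum_{|I|=d+1}m(\mathrm{pr}_{I*}X).$$
By Theorem \ref{main}, the non-zero terms of the sum have a positive lower bound. This proves (1).

For (2), choose $J$ with $|J|=d$ such that $X\to E^J$ is dominant. Suppose that all the hypersurfaces $\mathrm{pr}_{J\cup\{i\}}(X)$, $i\notin J$, are translates of abelian subvarieties. Then $X$ lies in a finite union of such translates of dimension $d$, which is excluded. So one of these hypersurfaces is not a translate. Apply Theorem \ref{geom}(2) to its quotient by its stabilizer. It gives $m\ge4^{-d-3}h(E)$, and (2) follows from the formula above.
\end{proof}

\end{document}
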